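# The Onsager and Obukhov–Corrsin thresholds for the inhomogeneous incompressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Giri and Koley constructed non-unique solutions of the density-dependent incompressible Euler equations with density and velocity in $C^{1/7-}$. We obtain $u\in C^\alpha$ and $\rho\in C^\sigma$ whenever $\alpha<1/3$ and $\alpha+2\sigma<1$, in every dimension $d\ge3$. The kinetic energy and the variance of the density can be prescribed simultaneously, and for this statement the range of exponents is optimal up to its boundary. We also show that every initial datum in these Hölder classes with $\alpha\le\sigma$ has infinitely many global solutions, with an arbitrarily small loss in the exponents.

## 1. Results

On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge3$, consider
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0. \tag{1}$$
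A *weak solution* is a continuous $(\rho,u)$ with $\rho>0$ that satisfies (1) in distributions for some $p$. Smooth solutions conserve
$$E(t)=\int\rho|u|^2\,dx,\qquad V(t)=\int\rho^2\,dx.$$

**Previous results.** Non-unique bounded solutions were constructed by Gebhard, Kolumbán and Székelyhidi [GKS]. The best Hölder result known to me is that of Giri and Koley [GK], which is also the one recorded in the recent paper [MQ]. It gives, for $d=3$ and $\alpha<1/7$, infinitely many solutions $\rho,u\in C^\alpha$ with nonconstant density and a common, specially constructed, initial datum.

The exponent $1/3$ is known for related systems: constant density (Isett [I]; with prescribed energy, [BDSV]), the Boussinesq equations [MNY, K], and compressible Euler (Mao and Qu [MQ]). Burczak, Székelyhidi and Wu [BSW] reach the range $\alpha<1/3$, $\alpha+2\sigma<1$ for a passive scalar, with a velocity that is not required to solve a momentum equation.

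**Theorem 1.** *Let $0<\alpha<1/3$, $\sigma>0$ and $\alpha+2\sigma<1$. Let $\mathsf E:[0,T]\to(0,\infty)$ and $\mathsf V:[0,T]\to(1,\infty)$ be smooth. There is a continuum of weak solutions, all coinciding on $[0,T/2]$, such that*
$$u\in C^\alpha,\quad\rho\in C^\sigma,\quad p\in C^0\quad\text{on }[0,T]\times\mathbb T^d,\qquad \int\rho=1,\quad E=\mathsf E,\quad V=\mathsf V.$$

Since $V>1$, the density is nonconstant at every time. Taking $\sigma=\alpha$ gives the theorem of [GK] with $1/3$ in place of $1/7$. Moreover, $E$ and $V$ may both be strictly decreasing.

**Theorem 2.** *Let $0<\alpha<\alpha_1\le\sigma_1$, $0<\sigma<\sigma_1$ and $\alpha_1+2\sigma_1\le1$. Let $\varrho\in C^\infty([0,T];C^{\sigma_1}(\mathbb T^d))$ be positive with $\int\varrho$ constant. Let $u^0,u^T\in C^{\alpha_1}$ be divergence free with $\int\varrho(0)u^0=\int\varrho(T)u^T$.*

*Then there is a weak solution with $\rho\in C^\sigma$ and $u\in C^\alpha$ on $[0,T]\times\mathbb T^d$ that equals $(\varrho(0),u^0)$ at $t=0$ and $(\varrho(T),u^T)$ at $t=T$. The quantity $\sup_t\|\rho-\varrho\|_{C^\sigma}$ can be made arbitrarily small. The pressure lies in $L^1_tC^0_x$ and is continuous for $0<t<T$.*

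In particular, **every** datum in $C^{\sigma_1}\times C^{\alpha_1}$ with positive density and divergence-free velocity has infinitely many $C^\sigma\times C^\alpha$ solutions on $[0,\infty)$. To see this, take $u^T$ constant, let $\varrho$ interpolate linearly to any smooth positive density of the same mass, and continue by translation after time $T$.

**Theorem 3.** *Let $(\rho,u)$ be a weak solution with $\sup_t(\|u\|_{C^\alpha}+\|\rho\|_{C^\sigma})<\infty$, where $\alpha,\sigma\in(0,1)$. If $\alpha>1/3$, then $E$ is constant. If $\alpha+2\sigma>1$, then $V$ is constant.*

So the range in Theorem 1 is optimal up to its boundary. The statement about $V$ is classical [Ey]. The statement about $E$ complements [LS, FGSW, CY]: it allows any $\sigma>0$ and assumes nothing about the pressure or about Hölder regularity in time. We do not treat $d=2$, the endpoint exponents, or the local energy inequality.

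**Method.** We use Isett's gluing [I], the potential estimates and space-dependent time cutoffs of [BDSV], and Mikado flows and densities [DS, MS]. Resetting the initial datum during gluing is an idea from [KMY]. Three further ingredients handle the variable density.

1. We keep the defect in the mass flux a gradient, so that its time derivative is a pressure. This removes the cubic "current" error of [GK].
2. A two-term Hodge estimate with rough weight (Lemma 4) gives the stability needed for gluing.
3. Gluing creates a large low-frequency pressure. We remove it and carry the resulting mass flux along an auxiliary family of pipes.

## 2. Notation and standard tools

We write $(\nabla u)_{ij}=\partial_ju_i$, $(\operatorname{div}X)_i=\partial_jX_{ij}$ and $m=\rho u$. A *gradient* is the gradient of a periodic function, and $\Delta^{-1}$ annihilates constants. $J_\ell$ is spatial mollification at scale $\ell$ with an even, nonnegative, compactly supported kernel. Put
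$$\mathcal G=\nabla\Delta^{-1},\quad \mathbb Q=\mathcal G\operatorname{div},\quad \mathbb P=I-\mathbb Q,\quad \mathcal Bf=\Delta^{-1}\big(\nabla\mathbb Pf+(\nabla\mathbb Pf)^T\big),\quad\mathcal K=\mathcal B\operatorname{div}.$$
The matrix $\mathcal Bf$ is symmetric and trace free, and $\mathcal B$ annihilates gradients. If $\int f=0$, then $\operatorname{div}\mathcal Bf=\mathbb Pf$.

A *pair* is a smooth $(\rho,u)$ with $\rho>0$ and $\operatorname{div}u=0$ whose mass $\int\rho$ and momentum $\int m$ are constant in time. With $D=\partial_t+u\cdot\nabla$, its *defects* are $F=-\mathcal GD\rho$ and $S=-\mathcal BDm$. Thus $F$ is a gradient and
$$D\rho+\operatorname{div}F=0,\qquad \mathbb PDm+\operatorname{div}S=0. \tag{2}$$

Fix $\epsilon\in(0,1)$. Let $0<\ell\le s\le a\le1$ and $\omega=a/\ell$. Implicit constants never depend on $\ell,s,a$ or $T$. We write $\|\cdot\|_\gamma$ for the spatial $C^\gamma$ norm, and set
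$$\|f\|=\|f\|_\epsilon,\qquad |f|_N=\sum_{j\le N}\ell^j\|\nabla^jf\|,\qquad \|f\|_*=\inf_{f=g+\operatorname{div}X}\Big(\frac{\|g\|}{as\omega}+\frac{\|X\|}{a}\Big).$$
Norms are taken at fixed time, and bounds are uniform in time. We use four standard facts.

* **Singular integrals.** A Fourier multiplier $\mathcal T$ with smooth symbol homogeneous of degree $0$ satisfies $|\mathcal Tf|_N\lesssim|f|_N$ and $|[u\cdot\nabla,\mathcal T]f|_N\lesssim|\nabla u|_N|f|_N$. See [C] and [BDSV, Appendices C, D]; the case $N>0$ follows from $N=0$ by differentiation. Multipliers of degree $-1$ or $-2$ map $C^0$ to $C^\epsilon$.
* **Transport.** If $|t-t_0|\sup\|\nabla u\|_0\le1$, then $\|f(t)\|\lesssim\|f(t_0)\|+|\int_{t_0}^t\|Df\||$.
* **Local existence.** Smooth data with positive density have a unique smooth local solution of (1) [Ma]; see also [Da].
* **Schauder estimate.** Let $U_\rho f$ be the unique divergence-free $h$ such that $\rho h-f$ is a gradient. It is found by solving $\operatorname{div}(\rho^{-1}\nabla\pi)=\operatorname{div}(f/\rho)$. If $\rho\gtrsim1$ and $\|\rho\|\lesssim1$, then $\|U_\rho f\|\lesssim\|f\|$.

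Differentiating the definition of $U_\rho$ and using induction gives
$$\partial U_\rho f=U_\rho\big(\partial f-(\partial\rho)U_\rho f\big),\qquad |U_\rho f|_N\lesssim|f|_N\quad\text{if }\rho\gtrsim1,\ |\rho|_N\lesssim1. \tag{3}$$

Write $f=O(A)$ if $|f|_N\lesssim_NA$ for all $N$. Call $(\rho,u)$ *$N$-regular* if
$$\rho\gtrsim1,\qquad |\rho|_N+|u|_N\lesssim1,\qquad|\nabla\rho|_N\lesssim s/\ell,\qquad|\nabla u|_N\lesssim\omega,$$
and *regular* if this holds for all $N$.

Given a divergence-free reference velocity with $\nabla u=O(\omega)$, write $f=O^1(A)$ if $f=O(A)$ and $Df=O(A\omega)$. This class is unchanged when $u$ is altered by $O(a)$. It respects products and multipliers of degree $0$, and $\nabla$ maps $O^1(A)$ to $O^1(A/\ell)$. It is also preserved by $U_\rho$ when $\rho\gtrsim1$ and $\rho=O^1(1)$. Indeed, for $h=U_\rho f$ the field $Dh-h\cdot\nabla u$ is divergence free, so
$$Dh=h\cdot\nabla u+U_\rho\big(Df-(D\rho)h+\nabla u^T(f-\rho h)-\rho\,h\cdot\nabla u\big).$$

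The classes $O_\infty$ and $O^1_\infty$ are defined in the same way with $C^0$ in place of $C^\epsilon$. By interpolation, $O^1(A)\subset O^1_\infty(A)\subset O^1(A\ell^{-\epsilon})$.

## 3. Stability estimates

**Lemma 4.** *Let $\rho\gtrsim1$ and $|\rho|_N\lesssim1$. Suppose $\operatorname{div}w=0$ and $\rho w-\nabla\pi=\operatorname{div}X+g$. Then $w=\operatorname{div}\Omega+h$ and $\pi=\pi_1+\pi_2$, with $\Omega$ antisymmetric, $\operatorname{div}h=0$, and*
$$|\Omega|_N+|\pi_1|_N\lesssim|X|_N,\qquad |h|_N+|\nabla\pi_2|_N\lesssim|g|_N+|\nabla\rho|_N|X|_N.$$

*Proof.* Let $v=\operatorname{div}(X/\rho)$, $\Omega=\Delta^{-1}(\nabla v-\nabla v^T)$ and $\psi=\Delta^{-1}\operatorname{div}v$. Then $v=\operatorname{div}\Omega+\nabla\psi$ and $|\Omega|_N+|\psi|_N\lesssim|X|_N$. Set $\pi_1=-\rho\psi$, $\pi_2=\pi-\pi_1$ and $h=w-\operatorname{div}\Omega$. Then
$$\rho h-\nabla\pi_2=g-\psi\nabla\rho+X\nabla\rho/\rho,$$
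and (3) applies. ∎

For two pairs with the same mass and momentum, set
$$\theta=\rho_1-\rho_2,\quad w=u_1-u_2,\quad\mu=m_1-m_2,\quad Y=\mathcal G\theta,\quad Z=\mathcal B\mu,\qquad \mathfrak d_N=\frac{|Y|_N}{\ell s}+\frac{|Z|_N}{\ell a}.$$

**Lemma 5.** *Let both pairs be $N$-regular, and let $D=\partial_t+u_2\cdot\nabla$.*

*(i) For every $f$, $w\cdot\nabla f=\operatorname{div}X_f$ with $|X_f|_N\lesssim\mathfrak d_N(\ell a|\nabla f|_N+as|f|_N)$.*

*(ii) We have*
$$\frac{|DY|_N}{\ell s}+\frac{|DZ|_N}{\ell a}\lesssim\omega\Big(\mathfrak d_N+\frac{|F_1-F_2|_N}{as}+\frac{|S_1-S_2|_N}{a^2}\Big).$$

*(iii) If $\mathfrak d_0\lesssim1$, then $|\theta|_N\lesssim s$, $|w|_N\lesssim a$, $\mathfrak d_N\lesssim1$, $|E_1-E_2|\lesssim a^2$ and $|V_1-V_2|\lesssim s^2$.*

*Proof.* Write $u=u_2$ and $\mu=\operatorname{div}Z+\nabla\pi$. Since $\mu=\rho_1w+u\operatorname{div}Y$,
$$\rho_1w-\nabla\pi=\operatorname{div}(Z-u\otimes Y)+Y\cdot\nabla u.$$
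Lemma 4 gives $|\Omega|_N+|\pi_1|_N\lesssim\ell a\,\mathfrak d_N$ and $|h|_N+|\nabla\pi_2|_N\lesssim as\,\mathfrak d_N$. For (i), take $X_f=\Omega^T\nabla f+fh$, componentwise if $f$ is a vector.

For (ii), subtract the equations (2):
$$\mathcal GD\theta=-\mathcal G(w\cdot\nabla\rho_1)-(F_1-F_2),\qquad \mathcal BD\mu=-\mathcal B(w\cdot\nabla m_1)-(S_1-S_2).$$
By (i), the first terms on the right are $\lesssim as\,\mathfrak d_N$ and $\lesssim a^2\mathfrak d_N$, respectively. Applying $D$ to $Y=\mathbb QY$ and $Z=\mathcal KZ$ gives
$$DY=\mathcal GD\theta+\mathbb Q(Y\cdot\nabla u)+[u\cdot\nabla,\mathbb Q]Y,$$
$$DZ=\mathcal BD\mu-\mathcal B(u\cdot\nabla\nabla\pi)+\mathcal K(Z\nabla u^T)+[u\cdot\nabla,\mathcal K]Z.$$
Here $\mathcal B(u\cdot\nabla\nabla\pi)=\mathcal K(\nabla\pi_2\otimes u-\pi_1\nabla u^T)$, which is $\lesssim a^2\mathfrak d_N$. The singular integral estimates now give (ii).

For (iii), use $\|f\|\lesssim\ell\|\nabla f\|+\|J_\ell f\|$ with $\theta=\operatorname{div}Y$ and $w=\operatorname{div}\Omega+h$. This gives $\|\theta\|\lesssim s$ and $\|w\|\lesssim a$. Derivatives of $\theta$ and $w$ are controlled by $N$-regularity. Since $\nabla Y$ and $\nabla Z$ are degree $0$ multipliers applied to $\theta$ and $\mu$, we get $\mathfrak d_N\lesssim1$. Finally,
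$$V_1-V_2=-\int Y\cdot\nabla(\rho_1+\rho_2),\qquad E_1-E_2=\int Y\cdot\nabla(u_1\cdot u_2)-\int Z:\nabla(u_1+u_2).\qquad∎$$

The next lemma will control the pressure.

**Lemma 6.** *Let both pairs be $0$-regular with $\mathfrak d_0\lesssim1$. Suppose $\|F_j\|\lesssim as$, $\|S_j\|\lesssim a^2$ and $\|\partial_tF_j\|_*\lesssim1$ for $j=1,2$, and $\|\mathbb Q(u_2\cdot\nabla u_2)\|\lesssim a\omega$. Then $\|\partial_t^2Y\|_*\lesssim1$.*

*Proof.* Let $D_j=\partial_t+u_j\cdot\nabla$ and $\nabla p_j=-\mathbb QD_jm_j$. From $\partial_tY=-(F_1-F_2)-\mathbb Q\mu$ we get
$$\partial_t^2Y=-\partial_t(F_1-F_2)+\mathbb Q\operatorname{div}(m_1\otimes u_1-m_2\otimes u_2)+\nabla(p_1-p_2).$$
The middle term is the gradient of a function of norm $\lesssim a$, so only the last term remains.

Write $D_ju_j=v_j+q_j$, where $q_j=\mathbb Q(u_j\cdot\nabla u_j)$ and $\operatorname{div}v_j=0$. By (2),
$$\rho_jv_j+\nabla p_j=-\rho_jq_j+\big[\operatorname{div}(u_j\otimes F_j-S_j)-F_j\cdot\nabla u_j\big].$$
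The solution $(v_j,\nabla p_j)$ depends linearly on the right side. By Lemma 4, the bracket contributes $\lesssim1$ to $\|\nabla p_j\|_*$.

Let $(v_j^\sharp,\nabla p_j^\sharp)$ be the contribution of $-\rho_jq_j$. Then $\|v_2^\sharp\|\lesssim a\omega$ and
$$\rho_1(v_1^\sharp-v_2^\sharp)+\nabla(p_1^\sharp-p_2^\sharp)=-\rho_1(q_1-q_2)-\theta(q_2+v_2^\sharp).$$
By Lemma 5(i), $q_1-q_2=\mathbb Q(w\cdot\nabla(u_1+u_2))=\nabla\psi$ with $\|\psi\|\lesssim a^2$. So the right side is $-\nabla(\rho_1\psi)$ plus a term of norm $\lesssim as\omega$. Apply Lemma 4 once more. ∎

**Lemma 7.** *Regular data at time $t_0$ generate a regular solution of (1) on $|t-t_0|\le c/\omega$, with $Du=O(\omega)$. The constant $c>0$ depends only on the $0$-regularity constants of the data.*

*Proof.* By local existence it suffices to prove a priori bounds of all orders. Let $A=Du$ and $q=\mathbb Q(u\cdot\nabla u)=\mathcal G\operatorname{tr}((\nabla u)^2)$. The equations and (3) give
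$$A=q-U_\rho(\rho q),\qquad \partial A=\partial q-U_\rho\big(\rho\,\partial q+(\partial\rho)A\big),$$
$$D\nabla u=\nabla A-(\nabla u)^2,\qquad D\nabla\rho=-\nabla u^T\nabla\rho.$$
Put $x_N=|\nabla u|_N/\omega+\ell|\nabla\rho|_N/s$.

Suppose $|t-t_0|\,\omega\sup x_0\le1$. The transport estimate and $\|A\|\lesssim\|u\|\|\nabla u\|$ give $\rho\gtrsim1$ and $\|\rho\|+\|u\|\lesssim1$. Hence $\|\nabla A\|\lesssim\omega^2x_0^2$ and $x_0(t)\lesssim1+\omega|\int_{t_0}^tx_0^2|$. A continuity argument gives $x_0\lesssim1$ for $|t-t_0|\le c/\omega$.

Suppose next that $x_{N-1}\lesssim1$ on this interval. Then $|\rho|_N+|u|_N\lesssim1$, $|q|_N+|A|_N\lesssim\omega$, and $|\nabla A|_N\lesssim\omega^2(1+x_N)$. Differentiate the two transport equations $N$ times. Each resulting product contains at most one factor of top order, so $x_N(t)\lesssim1+\omega|\int_{t_0}^t(1+x_N)|$. Gronwall's inequality closes the induction. ∎

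## 4. The iteration

Fix $0<\alpha<\sigma$ with $\iota:=(1-\alpha-2\sigma)/2>0$. Choose $0<\delta\le\frac14\min(\sigma-\alpha,\alpha\sigma)$ and set
$$\epsilon=\delta\iota/10,\qquad\gamma=\alpha/2,\qquad\varkappa=\alpha+\sigma+\iota=1-\sigma-\iota.$$
For small $\ell$ define
$$a=\ell^\alpha,\quad s=\ell^\sigma,\quad\lambda=\lceil\ell^{-1-\delta\varkappa}\rceil,\quad K=\lambda\ell,\quad L=\frac{\ell}{as},\quad\nu=\lceil\omega\rceil,\quad\ell_+=\ell^{1+\delta}.$$
The numbers $a_+,s_+,\omega_+$ correspond to $\ell_+$. Comparing exponents gives
$$s\lesssim a/K,\qquad s^\gamma\lesssim1/K,\qquad\ell\le L\le s,\qquad\lambda^\epsilon\lesssim\ell^{-2\epsilon},\qquad a^2\omega\ge s^2\omega\ge1. \tag{4}$$
Moreover, each of the following ratios tends to $0$ with $\ell$, even after multiplication by $\ell^{-2\epsilon}$:
$$\frac{s\lambda}{s_+/\ell_+},\quad\frac{a\lambda}{\omega_+},\quad\frac{as/K}{a_+s_+},\quad\frac{a^2/K}{a_+^2},\quad\frac{a\omega}{a_+\omega_+},\quad\frac{as\omega}{a_+s_+\omega_+},\quad\frac{as}{a_+},\quad\frac{as^2}{s_+^2}. \tag{5}$$
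Indeed, each is $\lesssim\ell^{\delta\iota}$.

The inductive hypotheses for a pair on $[0,T]$, $T\ge1$, are
$$\|\rho\|_\gamma+\|u\|_\gamma+\|1/\rho\|_0\le B, \tag{H0}$$
$$\|\nabla\rho\|\le s/\ell,\qquad\|\nabla u\|\le\omega,\qquad\|F\|\le as,\qquad\|S\|\le a^2, \tag{H1}$$
$$\|\mathbb Q(u\cdot\nabla u)\|\le a\omega,\qquad\|\partial_tF\|_*\le1, \tag{H2}$$
together with one of two versions of (H3).

**Case A.** Smooth functions $E_*,V_*$ are given with $|E_*'|,|V_*'|,|V_*''|\le1$, and
$$Ma^2\le E_*-E\le M'a^2,\qquad Ms^2\le V_*-V\le M's^2. \tag{H3}$$

**Case B.** For $t\in\{0,T\}$, states $(\rho^t,u^t)$ are given with $\operatorname{div}u^t=0$ and with the same mass and momentum as the pair. They satisfy $\|\rho^t\|_{\sigma+3\delta}+\|u^t\|_{\alpha+3\delta}+\|1/\rho^t\|_0\le B$, and
$$\|\mathcal G(\rho(t)-\rho^t)\|\le\ell s,\qquad\|\mathcal B(m(t)-m^t)\|\le\ell a. \tag{H3}$$

Finally, set $\Pi[\rho]=\partial_t^2\Delta^{-1}\rho$.

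**Proposition 8.** *Given $B$, there is $M$ such that the following holds for every $M'\ge3M$ and all sufficiently small $\ell$, uniformly in $T\ge1$. If $(\rho,u)$ satisfies (H0)–(H3) at scale $\ell$, there is a pair $(\rho_+,u_+)$ with the same mass and momentum such that:*

*(a) It satisfies (H1)–(H3) at scale $\ell_+$.*

*(b) $\|\rho_+-\rho\|_0+\lambda^{-1}\|\nabla_{t,x}\rho_+\|_0\lesssim s$ and $\|u_+-u\|_0+\lambda^{-1}\|\nabla_{t,x}u_+\|_0\lesssim a$.*

*(c) $\|\Pi[\rho_+]-\Pi[\rho]\|_0\lesssim a$. In case B, at times within $1/\omega$ of $\{0,T\}$, the bound is $a+as\omega$ instead.*

*(d) In case A the construction depends on a sign. The two signs give velocities whose $L^2$ distance at time $T$ is $\gtrsim a$. If two inputs agree on $[0,t_*]\subset[0,T]$, their outputs agree on $[0,t_*-2/\omega]$ for any choice of signs.*

We prove this in five steps. The constants in Steps 1 and 2 do not depend on $M$ or $M'$.

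### Step 1. Gluing

Let $\tau=T/n\in[c/(2\omega),c/\omega]$ with $n\in\mathbb N$, and let $t_i=i\tau$. Here $c=c(B)\le1$ is small. At time $t_i$ take the data
$$\big(J_\ell\rho,\ U_{J_\ell\rho}J_\ell m\big)(t_i).$$
In case B, for $t_i\in\{0,T\}$, use $(\rho^{t_i},m^{t_i})$ in place of $(\rho,m)(t_i)$. These data have the right mass and momentum, and they are regular by (3). Lemma 7 gives regular exact solutions $(\rho_i,u_i)$ on $|t-t_i|\le\tau$.

Compare $(\rho_i,u_i)$ with $(\rho,u)$. Since the kernel is even,
$$\|\mathcal G(J_\ell\rho-\rho)\|\lesssim\ell^2\|\nabla\rho\|\lesssim\ell s,\qquad\|\mathcal B(J_\ell m-m)\|\lesssim\ell a.$$
For the endpoint data in case B we use (H3) and
$$\|\mathcal G(J_\ell\rho^t-\rho^t)\|\lesssim\ell^{1+\sigma+3\delta-\epsilon}=o(\ell_+s_+),\qquad\|\mathcal B(J_\ell m^t-m^t)\|\lesssim\ell^{1+\alpha+3\delta-\epsilon}=o(\ell_+a_+). \tag{6}$$
Thus $\mathfrak d_0(t_i)\lesssim1$. Lemma 5(ii), the transport estimate and Gronwall's inequality give $\mathfrak d_0\lesssim1$ for $|t-t_i|\le\tau$.

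On $[t_i,t_{i+1}]$, let $\theta,w,\mu,Y,Z$ refer to the difference of the solutions with indices $i+1$ and $i$. By the triangle inequality and Lemma 5, $w=O(a)$, $Y=O^1(\ell s)$ and $Z=O^1(\ell a)$. Therefore
$$\theta=\operatorname{div}Y=O^1(s),\qquad w=U_{\rho_{i+1}}(\operatorname{div}Z-\theta u_i)=O^1(a),\qquad\mu=O^1(a).$$

Let $\chi$ be a fixed smooth function of $(t-t_i)/\tau$ that increases from $0$ to $1$ within the middle third of the interval. Write $f^\chi=\chi f_{i+1}+(1-\chi)f_i$, and define
$$\bar\rho=\rho^\chi,\qquad\bar u=U_{\bar\rho}m^\chi.$$
This is a pair on $[0,T]$. Since $m^\chi=\bar\rho u^\chi+\chi(1-\chi)\theta w$, we have
$$w_0:=\bar u-u^\chi=\chi(1-\chi)U_{\bar\rho}(\theta w)=O^1(as),\qquad z:=\bar m-m^\chi=O^1(as).$$
The field $z$ is a gradient, so $\mathcal B\partial_tz=0$. The defects are therefore
$$\bar F=-\chi'Y-z,\qquad\bar S=-\chi'Z-\mathcal K\big(z\otimes\bar u+m^\chi\otimes w_0-\chi(1-\chi)\mu\otimes w\big).$$
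They vanish unless $t/\tau\in[\frac13,\frac23]+\mathbb Z$. The glued pair is regular, and
$$\bar F=O^1(as),\qquad\bar S=O^1(a^2),\qquad\bar\rho,\bar u=O^1(1),\qquad\nabla\bar\rho=O^1(s/\ell). \tag{7}$$
The last bound uses $\bar D\bar\rho=-\operatorname{div}\bar F$. By convexity, $\mathfrak d_0\lesssim1$ between $(\bar\rho,\bar u)$ and $(\rho,u)$. Lemma 5(iii) then gives
$$\|\bar\rho-\rho\|\lesssim s,\qquad\|\bar u-u\|\lesssim a,\qquad|\bar E-E|\lesssim a^2,\qquad|\bar V-V|\lesssim s^2. \tag{8}$$

### Step 2. Removing the low-frequency pressure

**Profiles.** Fix finitely many nonzero $\xi_k\in\mathbb Z^d$ as follows. For $k\le d$, both $\xi_k$ and $\xi_{d+k}$ are the $k$-th basis vector. The remaining ones come from Nash's geometric lemma (see [DS]): there are smooth functions $\Gamma_k$ such that
$$R=\sum_{k>2d}\Gamma_k(R)^2\,\xi_k\otimes\xi_k$$
for all symmetric $R$ near $I$.

Since $d\ge3$, generic translates of closed geodesics in these directions are disjoint. So there are $\psi_k\in C^\infty(\mathbb T^d)$ with pairwise disjoint supports and $\xi_k\cdot\nabla\psi_k=0$, such that $\phi_k=\Delta\psi_k$ satisfies $\int\phi_k^2=1$. Integration by parts gives
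$$\int\phi_k=0,\qquad\int\phi_k\nabla\psi_k=0. \tag{9}$$

**Cutoffs.** In case A let $\kappa_0=\kappa_1=1$. In case B let $\kappa_0(t),\kappa_1(t)$ be cutoffs at scale $\tau$. The function $\kappa_0$ vanishes near $0$ and $T$ and equals $1$ on $[\tau/4,T-\tau/4]$. The function $\kappa_1$ is supported in that interval and equals $1$ on $[\tau/2,T-\tau/2]$.

Fix a smooth $\varsigma:\mathbb T^d\to[-\frac1{10},\frac1{10}]$ that equals $\frac1{10}$ on $\operatorname{supp}\psi_k$ and $-\frac1{10}$ on $\operatorname{supp}\psi_{d+k}$, for $k\le d$. Fix $\eta\in C_c^\infty((0,1);[0,1])$ equal to $1$ on $[\frac1{20},\frac{19}{20}]$. Set
$$\eta_i(t,x)=\kappa_0(t)\,\eta\big(t/\tau-i-\varsigma(\nu x)\big),\qquad-1\le i\le n.$$
These functions have disjoint supports, and $|\nabla_{t,x}^j\eta_i|\lesssim\omega^j$.

**The density correction.** From now on $Y=\mathcal G(\bar\rho-\rho)$. Lemma 5(ii) gives $\|DY\|\lesssim as$. Since $\partial_t\bar F=\bar D\bar F-\operatorname{div}(\bar F\otimes\bar u)$, we have $\|\partial_t\bar F\|_*\lesssim1$, and Lemma 6 gives $\|\partial_t^2Y\|_*\lesssim1$. Define
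$$y=\kappa_1J_LY,\qquad f=\partial_ty,\qquad\hat\rho=\bar\rho-\operatorname{div}y.$$
Using $\partial_tY=DY-\operatorname{div}(Y\otimes u)$ and $1/L=s\omega$, we obtain
$$\|\nabla^j\partial_t^ky\|\lesssim_j\ell s\,\omega^kL^{-j}\qquad(k=0,1,2;\ j\ge0). \tag{10}$$
Hence $\operatorname{div}y=O^1(as^2)$ and $f=O^1(as)$. The field $f$ is a gradient.

We have $\Pi[\hat\rho]-\Pi[\rho]=\Delta^{-1}\operatorname{div}\partial_t^2(Y-y)$. Where $\kappa_1\equiv1$ this equals $(I-J_L)\Delta^{-1}\operatorname{div}\partial_t^2Y$, so
$$\|\Pi[\hat\rho]-\Pi[\rho]\|\lesssim L\,as\omega+a\lesssim a. \tag{11}$$
At the remaining times it is $\lesssim a+as\omega$.

**Moving the flux $f$ into pipes.** Fix a smooth $1$-periodic $\zeta$ equal to $0$ on $[\frac1{20},\frac3{20}]$ and to $1$ on $[-\frac3{20},-\frac1{20}]$. Set
$$g=\sum_{k\le d}f_k\Big[\zeta(t/\tau)\,\phi_k^2(\nu x)+(1-\zeta(t/\tau))\,\phi_{d+k}^2(\nu x)\Big]\xi_k,\qquad G=\bar F+g.$$
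Then $g,G=O^1_\infty(as)$. Wherever $g$, $\bar F$ or $\bar S$ is nonzero, $\kappa_0=1$ and $t/\tau-\varsigma(\nu x)$ is at distance at least $\frac1{20}$ from $\mathbb Z$. Hence
$$\sum_i\eta_i^2G=G,\qquad\sum_i\eta_i^2\bar S=\bar S. \tag{12}$$
In case A, at each time $\sum_i\eta_i^2=1$ on at least one of the two families of pipes. So in that case
$$1\lesssim\vartheta(t):=d\int\sum_i\eta_i^2\,dx\le d.$$

Define
$$h=(\operatorname{div}y)\bar u+f-g,\qquad\hat u=\bar u+U_{\hat\rho}h,\qquad r=h-\hat\rho\,U_{\hat\rho}h.$$
The field $r$ is a gradient, and $r$ and $\hat u-\bar u$ are $O^1(as\ell^{-\epsilon})$. Thus $(\hat\rho,\hat u)$ is regular and satisfies the last two bounds in (7). We claim that $r$ is much smaller:
$$\|r\|\lesssim\ell^{-2\epsilon}as/K. \tag{13}$$

Let $b=J_L(1/\rho)$. The bounded operator $I-\hat\rho U_{\hat\rho}$ annihilates $\hat\rho\,\mathbb P(b(f-g))$. Therefore
$$\|r\|\lesssim as^2+\|1-\hat\rho b\|\,\|f-g\|+\|\mathbb Q(b(f-g))\|.$$
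By (H0), (8) and (4), $\|1-\hat\rho b\|\lesssim s+L^{\gamma-\epsilon}\lesssim\ell^{-\epsilon}/K$. Since $\phi_k$ and $\phi_{d+k}$ do not depend on $x_k$,
$$\operatorname{div}(b(g-f))=\sum_{k\le d}\partial_k(bf_k)\Big[\zeta\,(\phi_k^2-1)(\nu x)+(1-\zeta)(\phi_{d+k}^2-1)(\nu x)\Big].$$
Apply Lemma 9 below with $(L,\nu)$ in place of $(\ell,\lambda)$ and $\Phi(x)=x$; note that $\nu L\ge1/s$. It gives $\|\mathbb Q(b(f-g))\|\lesssim as\,\nu^\epsilon/(\nu L)\lesssim as^2\ell^{-\epsilon}$. This proves (13).

By construction, $\hat m+G=\bar m+(\bar F+f-r)$, and the bracket is a gradient. Hence $\int(\hat m+G)=\int m$. With $\hat D=\partial_t+\hat u\cdot\nabla$, the equations (2) for the glued pair become
$$\hat D\hat\rho+\operatorname{div}(G+r)=0,\qquad\mathbb P\big[\hat D(\hat m+G)+\operatorname{div}(\bar S+r')\big]=0. \tag{14}$$
Here $r'=\bar m\otimes\bar u-(\hat m+G)\otimes\hat u$, and $\|r'\|\lesssim as\ell^{-\epsilon}\lesssim\ell^{-\epsilon}a^2/K$.

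**Lemma 9 (nonstationary phase).** *Let $\lambda\in\mathbb N$ and $\ell\le1$, with $\lambda\ell$ at least a fixed positive power of $\lambda$. Let $\Phi:\mathbb T^d\to\mathbb T^d$ satisfy $|\nabla\Phi-I|\le\frac12$ and $\nabla\Phi=O_\infty(1)$. Let $b=O_\infty(A)$, and let $H\in C^\infty(\mathbb T^d)$ be fixed with mean zero. Then, for every $N$ and every multiplier $\mathcal T$ of degree $-j$, $j\in\{1,2\}$,*
$$\Big|\int bH(\lambda\Phi)\Big|\lesssim_NA\lambda^{-N},\qquad\|\mathcal T(bH(\lambda\Phi))\|\lesssim A\lambda^{\epsilon-j}.$$

*Proof.* With $\mathsf N=(\nabla\Phi)^{-1}$,
$$bH(\lambda\Phi)=\lambda^{-1}\operatorname{div}\big(b\,\mathsf N\,(\mathcal GH)(\lambda\Phi)\big)-\lambda^{-1}\partial_l(b\,\mathsf N_{lk})\,(\mathcal GH)_k(\lambda\Phi).$$
The last term has the original form, with amplitude $A/(\lambda\ell)$. Iterating, $bH(\lambda\Phi)$ is the divergence of a finite sum of such terms of amplitude $A/\lambda$, up to a remainder $\lesssim A\lambda^{-N}$ in $C^0$. This proves the integral bound and the case $j=1$. The case $j=2$ follows by applying the case $j=1$ to $\mathcal T\operatorname{div}$. ∎

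### Step 3. The perturbation

In case B let $P=Ma^2$ and $\beta=s$. In case A let
$$P(t)=\frac{E_*-\bar E-2Ma_+^2}{\vartheta},\qquad\beta(t)=\Big(\frac{V_*-\bar V-2Ms_+^2}{\vartheta}\Big)^{1/2}.$$
By (2),
$$\bar E'=\int\big(2\nabla\bar u:\bar S-\bar F\cdot\nabla|\bar u|^2\big),\qquad\bar V'=2\int\bar F\cdot\nabla\bar\rho.$$
So (7) gives $|\bar E'|\lesssim a^2\omega$, $|\bar V'|\lesssim s^2\omega$ and $|\bar V''|\lesssim s^2\omega^2$. Take $M$ large compared with the constants in (8). Using (H3) and (4), we get in both cases
$$P\ge\frac{Ma^2}{2d},\qquad\beta\ge s,\qquad P+\frac{|P'|}\omega\lesssim a^2,\qquad\beta+\frac{|\beta'|}{\omega}+\frac{|\beta''|}{\omega^2}\lesssim s. \tag{15}$$

Let $\Phi_i$ solve $\hat D\Phi_i=0$ with $\Phi_i(t_{\max(i,0)},x)=x$. We use it only within $2\tau$ of its initial time. For small $\ell$ we have $\|\nabla\hat u\|_0\le C(B)\omega$ with $C(B)$ independent of $c$, because $\|\nabla(\hat u-u^\chi)\|_0=o(\omega)$. The equation $\hat D\nabla\Phi_i=-\nabla\Phi_i\nabla\hat u$ then gives $|\nabla\Phi_i-I|\le C'(B)c$ and $\nabla\Phi_i=O^1_\infty(1)$.

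Put $\mathsf N_i=(\nabla\Phi_i)^{-1}$ and $\xi_{ik}=\mathsf N_i\xi_k$. Define
$$H_i=\hat\rho\,\beta^{-2}\sum_{k\le d}(\nabla\Phi_iG)_k^2\,\xi_{ik}\otimes\xi_{ik},\qquad R_i=\nabla\Phi_i\Big(I+\frac{\bar S-H_i}{P}\Big)\nabla\Phi_i^T.$$
We have $|\bar S|+|H_i|\le Ca^2$ with $C$ independent of $M$. Choosing $c$ small and then $M$ large therefore places $R_i$ in the domain of the $\Gamma_k$. Set
$$A_{ik}=\begin{cases}\eta_i\,\beta^{-1}(\nabla\Phi_iG)_k,&k\le d,\\ 0,&d<k\le2d,\\ \eta_i\,(P/\hat\rho)^{1/2}\,\Gamma_k(R_i),&k>2d.\end{cases}$$
By (7) and (15), $A_{ik}=O^1_\infty(a)$.

The antisymmetric matrix $\Omega_k=\xi_k\otimes\nabla\psi_k-\nabla\psi_k\otimes\xi_k$ satisfies $\operatorname{div}\Omega_k=\phi_k\xi_k$. Define
$$\Theta=\beta\sum_i\sum_{k\le d}\eta_i\,\phi_k(\lambda\Phi_i),\qquad W=\lambda^{-1}\operatorname{div}\sum_{i,k}A_{ik}\,\mathsf N_i\,\Omega_k(\lambda\Phi_i)\,\mathsf N_i^T.$$
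The field $W$ is divergence free and has mean zero. It splits as $W=W_o+W_c$, where
$$W_o=\sum_{i,k}A_{ik}\,\xi_{ik}\,\phi_k(\lambda\Phi_i),$$
and $W_c$ is a combination of the functions $(\partial_j\psi_k)(\lambda\Phi_i)$ with coefficients in $O^1_\infty(a/K)$.

Let $\mathcal H(A)$ denote sums of terms $bH(\lambda\Phi_i)$, boundedly many for each $i$. Here $b=O_\infty(A)$ is supported in $\operatorname{supp}\eta_i$, and $H$ is a fixed smooth periodic function. A subscript $0$ means that every $H$ has mean zero. A superscript $1$ means that $b=O^1_\infty(A)$. Elements of $\mathcal H(A)$ have $C^\epsilon$ norm $\lesssim A\lambda^\epsilon$. Lemma 9 applies to $\mathcal H_0(A)$, and $\hat D$ maps $\mathcal H_0^1(A)$ to $\mathcal H_0(A\omega)$.

By (15) and the bounds on $\eta_i$,
$$\Theta\in\mathcal H_0^1(s),\qquad\hat D\Theta\in\mathcal H_0^1(s\omega),\qquad W\in\mathcal H^1_0(a),\qquad W_c\in\mathcal H^1_0(a/K).$$
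Terms with different $(i,k)$ have disjoint supports. So (12) and the choice of $A_{ik}$ give
$$\Theta W_o=G+\sum_i\sum_{k\le d}\beta\eta_iA_{ik}\,\xi_{ik}\,(\phi_k^2-1)(\lambda\Phi_i), \tag{16}$$
$$\hat\rho\,W_o\otimes W_o=\bar S+P\sum_i\eta_i^2\,I+\sum_{i,k}\hat\rho A_{ik}^2\,\xi_{ik}\otimes\xi_{ik}\,(\phi_k^2-1)(\lambda\Phi_i). \tag{17}$$
Since $\xi_{ik}\cdot\nabla[\phi_k(\lambda\Phi_i)]=0$, taking the divergence of the oscillating sums costs only a factor $1/\ell$. By (9), $\Theta W_c\in\mathcal H_0^1(as/K)$. Consequently,
$$\Theta W-G\in\mathcal H^1_0(as),\qquad\operatorname{div}(\Theta W-G)\in\mathcal H_0^1(s\omega),\qquad W\cdot\nabla W\in\mathcal H(a\omega). \tag{18}$$

Let $\tilde\rho=\hat\rho+\Theta$ and $\tilde u=\hat u+W$. Then $\tilde m=\hat m+G+\tilde\mu$, where
$$\tilde\mu=\hat\rho W+\Theta\hat u+(\Theta W-G)\in\mathcal H_0^1(a).$$
We restore the mass and momentum by setting
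$$\rho_+=\tilde\rho-c_0(t),\qquad u_+=\tilde u-c_1(t),\qquad c_0=\int\Theta,\qquad c_1=\frac{\int\tilde\mu-c_0\int\hat u}{\int\rho}.$$
By Lemma 9 and the identity $\frac d{dt}\int(\cdot)=\int\hat D(\cdot)$, we have $|c_j|+|c_j'|\lesssim\lambda^{-10}$. Statement (b) now follows from (8) and the bounds above. In particular, $\rho_+>0$.

### Step 4. The new defects

Let $\tilde D=\partial_t+\tilde u\cdot\nabla$. By (14) and (18),
$$\tilde D\tilde\rho=\mathcal E-\operatorname{div}r,\qquad\mathcal E=\hat D\Theta+W\cdot\nabla\hat\rho+\operatorname{div}(\Theta W-G)\in\mathcal H_0^1(s\omega).$$
Hence $F_+=r-\mathcal G\mathcal E+\mathbb Q(c_1\tilde\rho)$. By (13) and Lemma 9,
$$\|F_+\|\lesssim\ell^{-2\epsilon}as/K.$$
Moreover,
$$\partial_tF_+=\big[\hat Dr-\mathcal G\hat D\mathcal E+\partial_t\mathbb Q(c_1\tilde\rho)\big]+\operatorname{div}\big[(\Delta^{-1}\operatorname{div}(\mathcal E\hat u))I-r\otimes\hat u\big].$$
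The first bracket has norm $\lesssim\ell^{-2\epsilon}as\omega$, and the second has norm $\lesssim\ell^{-2\epsilon}as$.

For the momentum,
$$\tilde D\tilde m=\hat D(\hat m+G)+\big[\hat D\tilde\mu+W\cdot\nabla(\hat m+G)\big]+\operatorname{div}(\tilde\mu\otimes W).$$
The bracket lies in $\mathcal H_0(a\omega)$. Since $s\lesssim a/K$, we have $\tilde\mu\otimes W-\hat\rho W_o\otimes W_o\in\mathcal H(a^2/K)$. By (17), $\operatorname{div}(\hat\rho W_o\otimes W_o)$ equals $\operatorname{div}\bar S$ plus a gradient plus an element of $\mathcal H_0(a\omega)$. The term $\operatorname{div}\bar S$ cancels against (14). The constants $c_0,c_1$ change $\tilde D\tilde m$ by $\lesssim\lambda^{-8}$ in $C^0$. Applying $\mathcal B$ and Lemma 9 gives
$$\|S_+\|\lesssim\ell^{-2\epsilon}a^2/K.$$

Next, $\mathbb Q(v\cdot\nabla v')$ is symmetric in divergence-free fields $v,v'$. Therefore
$$\mathbb Q(u_+\cdot\nabla u_+)=\mathbb Q\big(u\cdot\nabla u+(\hat u-u)\cdot\nabla(\hat u+u)+2W\cdot\nabla\hat u+W\cdot\nabla W\big).$$
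By (H2), (8) and (18), this has norm $\lesssim\ell^{-2\epsilon}a\omega$. Finally, $\|\nabla\rho_+\|\lesssim s\lambda^{1+\epsilon}$ and $\|\nabla u_+\|\lesssim a\lambda^{1+\epsilon}$. By (5), these bounds give (H1) and (H2) at scale $\ell_+$ once $\ell$ is small.

### Step 5. The remaining assertions

**(H3).** In case B, the functions $y,f,\Theta,W,c_0,c_1$ vanish at $t=0$ and $t=T$. So the output there equals the regularized endpoint data, and (6) gives (H3).

In case A, $|\hat E-\bar E|\lesssim as\ell^{-\epsilon}$ and $|\hat V-\bar V|\lesssim as^2$. Expand $E_+$ and $V_+$. The terms linear in $(\Theta,W)$ have negligible integrals by Lemma 9. The terms containing both $\Theta$ and $W$ are $\lesssim as$. For the squares use (17), $\operatorname{tr}\bar S=0$, and $\Theta^2-d\beta^2\sum_i\eta_i^2\in\mathcal H_0(s^2)$. We obtain
$$|E_+-\bar E-P\vartheta|\lesssim\ell^{-\epsilon}a^2/K,\qquad|V_+-\bar V-\beta^2\vartheta|\lesssim as^2.$$
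By (5), $E_*-E_+=(2M+o(1))a_+^2$ and $V_*-V_+=(2M+o(1))s_+^2$. This proves (H3).

**(c).** We have $\partial_t\Theta=\hat D\Theta-\hat u\cdot\nabla\Theta\in\mathcal H^1_0(s\lambda)$, and hence $\partial_t^2\Theta\in\mathcal H_0(s\lambda^2)$. Lemma 9 gives $\|\Pi[\Theta]\|\lesssim s\lambda^\epsilon\lesssim a$. Combine this with (11).

**(d).** The second sign consists of replacing $\eta_i$ by $-\eta_i$ for $i\ge n-1$. This changes no estimate and has no effect before time $T-2\tau$. It replaces $W(T)$ by $-W(T)$. The field $W(T)$ has mean zero, and $\|W(T)\|_{L^2}\gtrsim a$ by (17). Finally, the output on $[0,t_i]$ is determined by the sign and the input on $[0,t_i]$. This completes the proof of Proposition 8. ∎

## 5. Proofs of Theorems 1 and 2

Denote the exponents required in the theorem by $\alpha_0,\sigma_0$. Choose working exponents $\alpha>\alpha_0$ and $\sigma>\max(\sigma_0,\alpha)$ with $\alpha+2\sigma<1$. For Theorem 2, also require $\alpha<\alpha_1$ and $\sigma<\sigma_1$. Take $\delta$ so small that $(1+\delta)\alpha_0<\alpha$ and $(1+\delta)\sigma_0<\sigma$. For Theorem 2, also require $\alpha+3\delta\le\alpha_1$ and $\sigma+3\delta\le\sigma_1$.

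**Convergence.** Suppose a pair $(\rho_0,u_0)$ satisfies (H1)–(H3) at a small scale $\ell_0$, and (H0) with $B/2$. Iterate Proposition 8 with $\ell_{q+1}=\ell_q^{1+\delta}$, obtaining pairs $(\rho_q,u_q)$.

By (b) and (H1), the increments have $C^\gamma$ norm $\lesssim a_q\lambda_q^\gamma$. The sum of these bounds tends to $0$ with $\ell_0$, so (H0) persists. Likewise, $\sum a_q\lambda_q^{\alpha_0}$ and $\sum s_q\lambda_q^{\sigma_0}$ are finite and tend to $0$ with $\ell_0$. Interpolation in space-time gives $u_q\to u$ in $C^{\alpha_0}$ and $\rho_q\to\rho$ in $C^{\sigma_0}$, with $\rho\ge1/B$.

Since $F_q,S_q\to0$, the limit satisfies the continuity equation and $\mathbb P(\partial_tm+\operatorname{div}(m\otimes u))=0$. The continuity equation gives $\partial_t\mathbb Qm=-\nabla\Pi[\rho]$. So (1) holds with
$$p=\Pi[\rho]-\Delta^{-1}\operatorname{div}\operatorname{div}(m\otimes u).$$
The second term is continuous. By (c), $\Pi[\rho_q]$ converges uniformly in case A. In case B it converges in $L^1_tC^0_x$, and locally uniformly on $(0,T)\times\mathbb T^d$.

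**Proof of Theorem 1.** For $z>1$, let
$$\mathcal P_z(x)=\sum_{k\in\mathbb Z}\Big(\frac{z-1}{z+1}\Big)^{|k|/2}e^{2\pi ikx_1}.$$
This Poisson kernel is positive and smooth in $(z,x)$, with $\int\mathcal P_z=1$ and $\int\mathcal P_z^2=z$.

Choose $B$ so that $(\mathcal P_z,0)$ satisfies (H0) with $B/2$ whenever $\frac12(1+\min\mathsf V)\le z\le\max\mathsf V$. Take $M$ from Proposition 8, let $M'=3M\max\mathsf E/\min\mathsf E$, and then take $\ell_0$ small. Put $h=(Ma_0^2/\min\mathsf E)^{1/2}$ and $\Lambda=j/h$, where $j$ is a large integer. On $[0,\Lambda T]$ set
$$E_*(t)=h^2\mathsf E(t/\Lambda),\qquad V_*(t)=\mathsf V(t/\Lambda),\qquad\rho_0(t)=\mathcal P_{V_*(t)-2Ms_0^2},\qquad u_0=0.$$
Here $S_0=0$, while $F_0$, $\partial_tF_0$ and the derivatives of $E_*,V_*$ tend to $0$ as $j\to\infty$. So all hypotheses of case A hold for large $j$. Each sequence of signs gives a solution with $E=E_*$ and $V=V_*$.

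By (d), all these solutions agree up to time $\Lambda T-2\sum_q\omega_q^{-1}\ge\Lambda T/2$. Suppose two sequences first differ at step $q$. By (b) and (d), the final velocities then have $L^2$ distance at least $C^{-1}a_q-C\sum_{q'>q}a_{q'}$, which is positive for small $\ell_0$. So the solutions are distinct.

The rescaled solutions $\big(\rho(\Lambda t,jx),\,h^{-1}u(\Lambda t,jx),\,h^{-2}p(\Lambda t,jx)\big)$ have all the required properties. ∎

**Proof of Theorem 2.** Let $m_*(t)$ interpolate linearly between $\varrho(0)u^0$ and $\varrho(T)u^T$. For small $h>0$, define a pair on $[0,T/h]$ by
$$\rho_0(t)=J_{\ell_0}\varrho(ht),\qquad u_0(t)=h\,U_{\rho_0(t)}J_{\ell_0}m_*(ht).$$
Use case B with endpoint states $(\varrho(0),hu^0)$ and $(\varrho(T),hu^T)$.

First choose $B$ in terms of the data. Then choose $\ell_0$ so small that $\|\nabla\rho_0\|\le s_0/\ell_0$ and, by (6), so that (H3) holds for all $h\le1$. With $\ell_0$ fixed, the fields $u_0$, $F_0$, $\partial_tF_0$ and $S_0$ tend to $0$ in every spatial $C^k$ norm as $h\to0$. So the remaining hypotheses hold for small $h$.

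By (H3), the limit has the prescribed $\rho$ and $\mathbb Pm$ at both endpoints. It therefore has the prescribed velocity $u=U_\rho\mathbb Pm$. The required solution is $(\rho(t/h),h^{-1}u(t/h))$. Its density tends to $\varrho$ in $C^0_tC^{\sigma_0}_x$ as $\ell_0\to0$. ∎

## 6. Proof of Theorem 3

Write $f_\ell=J_\ell f$ and $g=m_\ell-\rho_\ell u_\ell$. The commutator estimate of [CET] gives $\|\nabla^jg\|_0\lesssim\ell^{\alpha+\sigma-j}$. Hence
$$\Big|\frac d{dt}\int\rho_\ell^2\Big|=2\Big|\int g\cdot\nabla\rho_\ell\Big|\lesssim\ell^{\alpha+2\sigma-1},$$
which proves the statement about $V$.

For $E$ we may assume $1/3<\alpha<1/2$. Use the notation of Section 2 with $\epsilon=\sigma$. Then $\rho_\ell=O(1)$ and $g=O(\ell^\alpha)$. Let
$$v=U_{\rho_\ell}\mathbb Pm_\ell=u_\ell+U_{\rho_\ell}g,\qquad f=m_\ell-\rho_\ell v.$$
By (3), $|v-u|+|f|\lesssim\ell^\alpha$ and $|\nabla v|\lesssim\ell^{\alpha-1}$.

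Both $\rho_\ell$ and $\mathbb Pm_\ell$ are $C^1$ in time, so $v$ is too. Since $v$ is divergence free and $f$ is a gradient,
$$\frac12\frac d{dt}\int\rho_\ell|v|^2=\int\nabla v:\big((m\otimes u)_\ell-v\otimes m_\ell\big)=\int\nabla v:R+\int f\cdot\mathbb Q(v\cdot\nabla v),$$
where $R(x)=J_\ell\big[\rho\,(u-v(x))\otimes(u-v(x))\big](x)$. We have $|R|\lesssim\ell^{2\alpha}$.

Also $\mathbb Q(v\cdot\nabla v)=\mathbb Q\operatorname{div}((v-b)\otimes(v-b))$ for every constant vector $b$, and the kernel of $\mathbb Q\operatorname{div}$ is bounded by $C|x-y|^{-d-1}$ off the diagonal. Taking $b=v(x)$ gives
$$|\mathbb Q(v\cdot\nabla v)(x)|\lesssim\int_0^1\min\big(\ell^{2\alpha-2}r^2,\,r^{2\alpha}\big)\frac{dr}{r^2}\lesssim\ell^{2\alpha-1}.$$
Thus $|\frac d{dt}\int\rho_\ell|v|^2|\lesssim\ell^{3\alpha-1}$. Letting $\ell\to0$ shows that $E$ is constant. ∎

## References

[BDSV] T. Buckmaster, C. De Lellis, L. Székelyhidi Jr., V. Vicol, *Onsager's conjecture for admissible weak solutions*, Comm. Pure Appl. Math. 72 (2019).

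[BSW] J. Burczak, L. Székelyhidi Jr., B. Wu, *Scalar anomalous dissipation and optimal regularity via iterated homogenization*, arXiv:2604.13912.

[C] P. Constantin, *Lagrangian–Eulerian methods for uniqueness in hydrodynamic systems*, Adv. Math. 278 (2015).

[CET] P. Constantin, W. E, E. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994).

[CY] R. M. Chen, C. Yu, *Onsager's energy conservation for inhomogeneous Euler equations*, arXiv:1706.08506.

[Da] R. Danchin, *On the well-posedness of the incompressible density-dependent Euler equations in the $L^p$ framework*, J. Differential Equations 248 (2010).

[DS] S. Daneri, L. Székelyhidi Jr., *Non-uniqueness and h-principle for Hölder-continuous weak solutions of the Euler equations*, arXiv:1603.09714.

[Ey] G. Eyink, *Intermittency and anomalous scaling of passive scalars in any space dimension*, Phys. Rev. E 54 (1996).

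[FGSW] E. Feireisl, P. Gwiazda, A. Świerczewska-Gwiazda, E. Wiedemann, *Regularity and energy conservation for the compressible Euler equations*, arXiv:1603.05051.

[GK] V. Giri, U. Koley, *Non-uniqueness of Hölder continuous solutions for inhomogeneous incompressible Euler flows*, arXiv:2407.15884.

[GKS] B. Gebhard, J. Kolumbán, L. Székelyhidi Jr., *A new approach to the Rayleigh–Taylor instability*, Arch. Ration. Mech. Anal. 241 (2021).

[I] P. Isett, *A proof of Onsager's conjecture*, Ann. of Math. 188 (2018).

[K] U. Koley, *An Onsager type theorem for the Euler–Boussinesq equations in two spatial dimensions*, arXiv:2502.04803.

[KMY] C. Khor, C. Miao, W. Ye, *Infinitely many non-conservative solutions for the three-dimensional Euler equations with arbitrary initial data in $C^{1/3-\epsilon}$*, preprint (2022).

[LS] T. Leslie, R. Shvydkoy, *The energy balance relation for weak solutions of the density-dependent Navier–Stokes equations*, arXiv:1602.08527.

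[Ma] J. Marsden, *Well-posedness of the equations of a non-homogeneous perfect fluid*, Comm. Partial Differential Equations 1 (1976).

[MNY] C. Miao, Y. Nie, W. Ye, *On Onsager's type conjecture for the inviscid Boussinesq equations*, arXiv:2406.05337.

[MQ] S. Mao, P. Qu, *An Onsager-type theorem for the compressible Euler equations*, arXiv:2610.41499.

[MS] S. Modena, L. Székelyhidi Jr., *Non-uniqueness for the transport equation with Sobolev vector fields*, Ann. PDE 4 (2018).
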